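\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\STame}{STame}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GG}{\mathbb{G}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
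\newcommand{\fs}{\mathfrak{s}}
\newcommand{\hs}{\widehat{\mathfrak{s}}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fsl}{\mathfrak{sl}}

\title{Abstract Actions of Polynomial Automorphism Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
For $n\geq 3$ and an arbitrary irreducible complex variety $X$, we describe all abstract homomorphisms from the group of tame automorphisms of $\AA^n$ with Jacobian one to $\Bir(X)$. They arise from points of $\AA^n$ with values in finite-dimensional algebras, twisted by a $K_2$-cocycle that cannot be omitted.

As a consequence, the automorphism group of a normal variety contains a copy of $\Aut(\AA^n)$ if and only if the variety is a product $\AA^n\times Z$. We also determine all normal varieties whose automorphism group is isomorphic to $\Aut(\AA^n)$. For these varieties and $n\geq3$, this settles a question of Kraft, Regeta and van Santen.
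\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Varieties are defined over $\CC$ unless another field is named, and group homomorphisms are not assumed to be continuous. Kraft, Regeta and van Santen asked to what extent the abstract group $\Aut(\AA^n)$ determines the variety $\AA^n$ \cite{KRS21}. They observed that $\AA^n\times Z$ has the same automorphism group whenever $Z$ is complete and has no non-trivial automorphisms. Our first result says that products are the only normal examples, even if one asks merely for a subgroup:

\begin{theorem}\label{thm:cyl}
Let $n\geq3$ and let $X$ be a normal irreducible variety.
\begin{enumerate}
\item $\Aut(X)$ has a subgroup isomorphic to $\Aut(\AA^n)$ if and only if $X\simeq\AA^n\times Z$ for some variety $Z$.
\item $\Aut(X)$ is isomorphic to $\Aut(\AA^n)$ if and only if $X\simeq\AA^n\times Z$, where $\Aut(Z)$ is trivial and $\OO(Z)=\CC$.
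\end{enumerate}
Moreover, $\AA^n$ is the only irreducible variety of dimension at most $n$, normal or not, whose automorphism group contains a copy of $\Aut(\AA^n)$.
\end{theorem}

Earlier results start from an isomorphism of the two groups and restrict the geometry of $X$. Kraft treated affine varieties and isomorphisms of ind-groups \cite{Kr17}. The paper \cite{KRS21} covers smooth quasi-projective varieties of dimension at most $n$ with non-zero Euler characteristic and finite Picard group, as well as certain toric varieties. Cantat, Regeta and Xie settled the case of connected affine varieties \cite{CRX23}.

Theorem~\ref{thm:cyl} comes from the solution of a more general problem, that of describing the actions of polynomial automorphism groups on varieties of arbitrary dimension. Let $\SAut(\AA^n)$ be the group of automorphisms with Jacobian determinant one, and let $\STame(\AA^n)$ be its subgroup of tame automorphisms. The automorphisms of $\Aut(\AA^n)$ are known for $n=2$ \cite{De06}, and for $n\geq3$ they are known on the tame subgroup \cite{KS13}. There are lower bounds for the dimension of a variety on which such groups act \cite{Ca14,CX18}. Urech classified the algebraic actions of the Cremona group of rank $n$ in dimension $n+1$, on the subgroup generated by linear and monomial maps \cite{Ur18}.

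One source of actions is familiar from the work of Borel and Tits on algebraic groups \cite{BT73}. Let $A$ be a finite-dimensional commutative algebra over an algebraically closed field $L$, equipped with a ring homomorphism $\CC\to A$. Then polynomial automorphisms act on the $L$-variety $A^n$ by substitution. This accounts for tuples of points, for jets, and for twists by field embeddings and derivations. There is a second source. The Jacobian matrix $J_g$ of $g\in\SAut(\AA^n)$ lifts to a Steinberg group, uniquely up to $K_2(\CC)$. We use this in Section~\ref{sec:steinberg} to construct an action
\[
 g\cdot(a,h)=\bigl(g(a),\,\theta_a(J_g)\,h\bigr)
 \qquad\text{on}\qquad W_A=A^n\times\mathbf H_A,
\]
where $\mathbf H_A$ is a central extension of $\SL_{n+3}(A)$ by a quotient of $\Omega^1_{A/L}/dA$. Every action is obtained from one of these:

\begin{theorem}\label{thm:main}
Let $n\geq3$, let $X$ be an irreducible variety, and let $\rho\colon\STame(\AA^n)\to\Bir(X)$ be a homomorphism. Then there are an algebraically closed field $L\supseteq\CC$, a finite-dimensional commutative $L$-algebra $A$, a ring homomorphism $\CC\to A$, an irreducible orbit closure $Y\subseteq W_A$, and an equivariant embedding of fields $\CC(X)\hookrightarrow L(Y)$ over $\CC$.
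\end{theorem}

Conversely, every stable subfield of $L(Y)$ that is finitely generated over $\CC$ defines a homomorphism. The variety $W_A$ cannot be replaced by $A^n$; see Example~\ref{ex:exotic}. The following consequence is an algebraic counterpart of the orbit classification of Chen and Mann for groups of diffeomorphisms \cite{CM23}:

\begin{corollary}\label{cor:sym}
Let $n\geq3$ and let $\rho\colon\STame(\AA^n)\to\Bir(X)$ be non-trivial. Then there are an integer $d\geq1$, a field embedding $\sigma\colon\CC\to\CC$ and a dominant rational map $\pi\colon X\dashrightarrow\Sym^d(\AA^n)$ such that $\pi\circ\rho(g)=g^\sigma\circ\pi$ for all $g$. In particular, $\rho$ is injective.
\end{corollary}

Here $g^\sigma$ is obtained by applying $\sigma$ to the coefficients of $g$. The group $\STame(\AA^3)$ is far from simple \cite{LP19}, but the corollary shows that none of its non-trivial proper quotients acts faithfully on a variety. The situation is different for $n=2$, where the group acts doubly transitively on the Calogero--Moser spaces \cite{BEE16}.

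Although $\SAut(\AA^3)$ contains wild automorphisms \cite{SU04}, these never obstruct the extension of an action:

\begin{corollary}\label{cor:ext}
For $n\geq3$, every homomorphism $\STame(\AA^n)\to\Bir(X)$ extends to $\SAut(\AA^n)$.
\end{corollary}

We do not claim that the extension is unique.

\subsection*{Outline of the proofs and organization of the paper}
Section~\ref{sec:prel} fixes notation and constructs $W_A$. In Section~\ref{sec:unip} we show that $\rho$ sends elementary automorphisms to unipotent elements. We combine the Lang--N\'eron theorem with the results of Regeta, Urech and van Santen on connected commutative subgroups of $\Bir(X)$ \cite{RUS24b}. The uncountability of $\CC$ enters through the neutral component of a closed subgroup, as it does in \cite{KRS21,CRX23,RUS24b}.

The unipotent elements give vector fields on $X$, and in Section~\ref{sec:lie} we compute the relations between them. They need not satisfy the relations of the divergence-free vector fields. They do satisfy those of the abelian extension given by the cocycle $\tr(J_\xi\,dJ_\eta)$, which is known from the theory of toroidal Lie algebras \cite{EM94}. Billig integrated this cocycle for diffeomorphisms of a torus by combining the Jacobian with a central extension of the gauge group \cite{Bi03}. The construction of $W_A$ is an algebraic version of his idea. Steinberg groups play a related role for linear representations of Chevalley groups \cite{Ra11}.

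In Section~\ref{sec:codim} we show that subalgebras of finite codimension contain congruence subalgebras, which produces the algebra $A$. We prove Theorem~\ref{thm:main} in Section~\ref{sec:class} and deduce the other statements in Section~\ref{sec:appl}.

\section{Notation and preliminary results}\label{sec:prel}

Throughout, $n\geq3$, $G=\STame(\AA^n)$, and $X$ is an irreducible variety with function field $M$. We write $F$ for $\CC$ when it serves as the field of coefficients of $G$, since there it is only used as an abstract field. We put $R=F[x_1,\dots,x_n]$ and regard $R$ as a $\QQ$-algebra.

\subsection{Shears}
We identify $v\in\QQ^n$ with a constant vector field. A \emph{shear} is a vector field $fv$ with $0\neq v\in\QQ^n$, $f\in R$ and $v(f)=0$. Its time-one map is $\exp(fv)\colon p\mapsto p+f(p)v$. It is a \emph{coordinate shear} if $v=\partial_i$ for some $i$. The time-one maps of the coordinate shears generate $G$, and $G$ contains $\SL_n(F)$.

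Let $\fs$ be the $\QQ$-Lie algebra of divergence-free vector fields with coefficients in $R$. Then $\fs=\bigoplus_{b\geq0}F\otimes_\QQ\fs_b$, where $\fs_b$ consists of the fields whose coefficients are rational forms of degree $b$. The $\fsl_n(\QQ)$-module $\fs_b$ is irreducible with highest weight vector $x_1^b\partial_n$. It is spanned by the shears $\ell^bv$, where $\ell$ is a rational linear form with $\ell(v)=0$. The Jacobian matrices $J_\xi=(\partial_j\xi_i)$ satisfy
\begin{equation}\label{eq:jac}
 J_{[\xi,\eta]}=\xi(J_\eta)-\eta(J_\xi)+J_\eta J_\xi-J_\xi J_\eta .
\end{equation}
Put $C(R)=\Omega^1_{R/\QQ}/dR$, and let $\hs=\fs\oplus C(R)$ be the Lie algebra with bracket
\[
 [(\xi,\omega),(\eta,\omega')]=\bigl([\xi,\eta],\ \LL_\xi\omega'-\LL_\eta\omega+\tr(J_\xi\,dJ_\eta)\bigr),
\]
where $\LL$ is the Lie derivative. We write $\xi$ for $(\xi,0)$.

The coordinate shears generate $\hs$. Indeed, the cocycle vanishes if one argument lies in $\fsl_n(\QQ)$, so the subalgebra they generate contains $\fs\oplus0$. The values of the cocycle on pairs $c\ell^av$, $c'm^bw$ span $C(R)$.

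\subsection{Results on $\Bir(X)$}
We give $\Bir(X)$ its Zariski topology. An element is \emph{unipotent} if it lies in the image of a rational $\GG_a$-action. We use the following results.
\begin{itemize}
\item[(B1)] The neutral component $H^\circ$ of a closed subgroup $H\subseteq\Bir(X)$ is closed and has countable index in $H$ \cite[Corollary~4.11]{RUS24a}.
\item[(B2)] Let $H$ be closed, connected and commutative, and let $E=M^H$. The geometric generic fibre $X_{\bar E}$ is irreducible and the inclusion $H\to\Bir(X_{\bar E})$ is continuous. The closure of its image is a connected commutative algebraic group with a dense orbit \cite[Theorem~1.6]{RUS24a}, \cite[Theorem~3.3, Corollaries~3.8 and~3.11]{RUS24b}.
\item[(B3)] An element of $H$ is unipotent if its image in $\Bir(X_{\bar E})$ is unipotent \cite[Proposition~4.2]{RUS24b}.
\end{itemize}
A rational $\GG_a$-action is determined by its values at the integers. Hence a unipotent element $u$ is the time-one map of a unique such action, and we denote the corresponding vector field by $\log u\in\Der_\CC(M)$. For the same reason, the flows of commuting unipotent elements $u,u'$ commute. Thus $uu'$ is unipotent and $\log(uu')=\log u+\log u'$.

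\subsection{The varieties $W_A$}\label{sec:steinberg}
Let $N=n+3$, and let $K_2(N,-)$ be the kernel of $\St_N(-)\to\SL_N(-)$. We recall three facts.
\begin{itemize}
\item[(K1)] $\SL_N(R)$ and $\SL_N(R[t])$ are generated by elementary matrices \cite{Su77}.
\item[(K2)] $K_2(N,F)\to K_2(N,R)$ is bijective. This follows from stability for $K_2$ in the range $N\geq\dim R+3$ \cite{vdK76} and from $K_2(R)=K_2(F)$ \cite{Qu73}.
\item[(K3)] $K_2(n,F)\to K_2(N,F)$ is surjective, since the target is generated by symbols \cite[\S9]{Mi71}.
\end{itemize}

Let $L$ be an algebraically closed field of characteristic zero. Let $A$ be a finite-dimensional commutative $L$-algebra with radical $\fr$ and with a ring homomorphism $F\to A$. Put $C(A)=\Omega^1_{A/L}/dA$. The cocycle $\tr(P\,dQ)$ defines a central extension $\fsl_N(A)\oplus C(A)$ of $\fsl_N(A)$ \cite{KL82}. It is the semidirect product of $\fsl_N(A/\fr)$ and a nilpotent ideal. Hence it is the Lie algebra of an algebraic $L$-group
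\[
 \mathbf G_A=\SL_N(A/\fr)\ltimes\mathbf U_A
\]
with $\mathbf U_A$ unipotent, and $\mathbf G_A$ is a central extension of $\SL_N(A)$ by the vector group $C(A)$.

The cocycle vanishes on strictly triangular matrices, for any ordering of the indices. Therefore the elements $\exp(rE_{ij},0)$, $r\in A$, satisfy the Steinberg relations and define a homomorphism $\St_N(A)\to\mathbf G_A$. Let $Z_A\subseteq C(A)$ be the Zariski closure of the image of $K_2(N,F)$, and put
\[
 \mathbf H_A=\mathbf G_A/Z_A,\qquad \widetilde W_A=A^n\times\mathbf G_A,\qquad W_A=A^n\times\mathbf H_A .
\]
A point $a\in A^n$ defines a ring homomorphism $R\to A$. By (K1) and (K2), the composition $\St_N(R)\to\St_N(A)\to\mathbf H_A$ factors through a homomorphism $\theta_a\colon\SL_N(R)\to\mathbf H_A$. For a fixed matrix, its value is a regular function of $a$. We embed $\SL_n$ in $\SL_N$ as the upper left block. By the chain rule,
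\[
 g\cdot(a,h)=(g(a),\theta_a(J_g)h)
\]
is an action of $\SAut(\AA^n)$ on $W_A$ by automorphisms over $L$.

For a coordinate shear $\xi=f\partial_i$, the matrix $J_{\exp\xi}$ has the preferred lift $\prod_{j\neq i}x_{ij}(\partial_jf)\in\St_N(R)$. Thus the flow of $\xi$ lifts to a $\GG_a$-action on $\widetilde W_A$. Trivialize the tangent bundle of $\mathbf G_A$ by right translations. For $(\xi,\omega)\in\hs$ define a vector field on $\widetilde W_A$ by
\begin{equation}\label{eq:delta}
 \delta(\xi,\omega)_{(a,h)}=\bigl(\xi(a),\ (J_\xi(a),\,-a^*\omega)\bigr).
\end{equation}
The bracket of right-invariant fields is the negative of the Lie bracket, so \eqref{eq:jac} shows that $\delta$ is a homomorphism of Lie algebras. For a coordinate shear $\xi$, the field $\delta(\xi)$ generates the lifted flow. These fields descend to $W_A$.

\section{The images of shears are unipotent}\label{sec:unip}

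From now on we fix a homomorphism $\rho\colon G\to\Bir(X)$.

\begin{proposition}\label{prop:unip}
For every shear $\xi$, the element $\rho(\exp\xi)$ is unipotent.
\end{proposition}

\begin{proof}
After conjugation by $\SL_n(\QQ)$, the map $\exp\xi$ is a product of commuting elements of groups of the form $U=\{\exp(cx^\alpha\partial_n)\mid c\in F\}$ with $\alpha_n=0$. It suffices to treat such a group $U\simeq F$, which we write additively. The diagonal torus $T\subseteq\SL_n(F)$ acts on $U$ through a non-trivial character. Hence it is transitive on $U\setminus\{0\}$.

Let $H$ be the closure of $\rho(U)$, a commutative group. By (B1), the subgroup $U\cap\rho^{-1}(H^\circ)$ has countable index in $U$, so it is non-zero. It is $T$-stable and therefore equals $U$. Thus $H$ is connected.

Let $E=M^H$, and let $P\subseteq\Bir(X_{\bar E})$ be the algebraic group given by (B2). The image of $U$ is dense in $P$. The dense orbit of $P$ is free, so $X_{\bar E}$ is equivariantly birational to $P$. Choose a finite extension $E'$ of $E$ over which $P$ and this birational map are defined. The elements of $\rho(U)$ are defined over $E$, so $U$ maps into $P(E')$.

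Choose $t\in T$ acting on $U$ as multiplication by $2$. Then $\rho(t)$ normalizes $H$ and preserves $E$. Extend its action on $E$ to a $\CC$-automorphism of $\bar E$. Conjugation by $\rho(t)$ then gives an isomorphism of algebraic groups $\varphi\colon P^\tau\to P$, for some $\tau\in\Aut(\bar E/\CC)$, such that
\begin{equation}\label{eq:two}
 \varphi(u^\tau)=2u\qquad\text{for all $u$ in the image of $U$.}
\end{equation}

Let $B$ be the largest abelian variety quotient of $P$, and let $B_0$ be its $E'/\CC$-trace. In characteristic zero, $B_0\times_\CC E'$ embeds in $B$. The group $B(E')/B_0(\CC)$ is finitely generated by the Lang--N\'eron theorem; see \cite{Co06}. Since $U$ is divisible, it maps into $B_0(\CC)$. By density, $B=B_0\times_\CC E'$. Now $\tau$ fixes $B_0$ and its complex points. By \eqref{eq:two}, multiplication by $2$ is an automorphism of $B$, so $B=0$.

Thus $P$ is linear. After enlarging $E'$, its largest torus quotient is $\GG_m^r$ over $E'$. The group $E'^*/\CC^*$ is free abelian, so $U$ maps into $(\CC^*)^r$. The same argument gives $r=0$. Hence $P$ is unipotent, and (B3) applies.
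\end{proof}

For a shear $\xi$ we put $D(\xi)=\log\rho(\exp\xi)$. We have $D(g_*\xi)=\rho(g)_*D(\xi)$ whenever $g\in G$ and both $\xi$ and $g_*\xi$ are shears. The map $D$ is additive, hence $\QQ$-linear, on the shears with a fixed direction.

\begin{lemma}\label{lem:rel}
Let $\xi=fv$ and $\eta=f'w$ be shears with $w(f)=0$. Then $[\xi,\eta]=fv(f')w$ is a shear, and $[D\xi,D\eta]=D[\xi,\eta]$.
\end{lemma}

\begin{proof}
The field $(\exp t\xi)_*\eta=\sum_j\frac{(-t)^j}{j!}(\ad\xi)^j\eta$ is a finite sum of shears with direction $w$. Therefore
\[
 \rho(\exp t\xi)_*D\eta=\sum_j\frac{(-t)^j}{j!}D\bigl((\ad\xi)^j\eta\bigr)\qquad\text{for all $t\in\QQ$.}
\]
Both sides are rational in $t$. Differentiating at $t=0$ gives the claim.
\end{proof}

\section{The Lie algebra of an action}\label{sec:lie}

The aim of this section is the following result.

\begin{theorem}\label{thm:lie}
The map $D$ extends to a homomorphism of $\QQ$-Lie algebras $\widehat D\colon\hs\to\Der_\CC(M)$.
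\end{theorem}

\begin{lemma}\label{lem:linear}
The map $D$ extends to a $\QQ$-linear map $\fs\to\Der_\CC(M)$.
\end{lemma}

\begin{proof}
For a shear $\xi$, write $\bar\xi=(\xi,D\xi)$ in the product Lie algebra $\fs\times\Der_\CC(M)$. By Lemma~\ref{lem:rel}, the elements $e_{ij}=\overline{x_i\partial_j}$ satisfy $[e_{ij},e_{jk}]=e_{ik}$ for $i\neq k$, and $[e_{ij},e_{kl}]=0$ for $j\neq k$, $i\neq l$. Since $n\geq3$, these relations present $\fsl_n(\QQ)$.

Fix $c\in F^*$ and $b\geq0$, and let $\eta=cx_1^b\partial_n$. Lemma~\ref{lem:rel} computes the action of $e_{ij}$ with $i\neq n$ on all $\overline{f\partial_n}$. Applied with the roles of the two shears exchanged, it also computes the action of $e_{n,n-1}$ and $e_{n-1,n}$ on $\bar\eta$ and on $\overline{cx_1^b\partial_{n-1}}$. Here we use $n-1\neq1$. It follows that $\bar\eta$ is a highest weight vector of the same weight as $\eta$, and that each $e_{i+1,i}$ acts nilpotently on it. So $\bar\eta$ generates a finite-dimensional irreducible module \cite[\S21.4]{Hu72}. This module projects isomorphically onto $c\,\fs_b$, and is thus the graph of a linear map.

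The graph is stable under the operators $\exp(t\ad e_{ij})$ for $t\in\QQ$. These generate the action of $\SL_n(\QQ)$ by $(g_*,\rho(g)_*)$. Hence the graph contains $\overline{c\ell^bv}$ whenever $\ell(v)=0$. The resulting linear maps are additive in $c$, so they combine to a linear map on $\fs$. Every shear is a sum of shears $c\ell^bv$ with the same direction, so this map extends $D$.
\end{proof}

Put $\beta(\xi,\eta)=[D\xi,D\eta]-D[\xi,\eta]$ for $\xi,\eta\in\fs$.

\begin{lemma}\label{lem:defect}
There is an alternating $\QQ$-bilinear map $\langle\ ,\ \rangle\colon R\times R\to\Der_\CC(M)$ such that $\beta(\xi,\eta)=\sum_{i,j}\langle\partial_j\xi_i,\partial_i\eta_j\rangle$.
\end{lemma}

\begin{proof}
Fix $c,c'\in F$ and $a,b\geq0$. On the set $\ell(v)=m(w)=0$, the expression $\beta(c\ell^av,c'm^bw)$ is given by a polynomial of multidegree $(a,1,b,1)$ in $(\ell,v,m,w)$. It takes values in a finite-dimensional $\QQ$-vector space. By Lemma~\ref{lem:rel}, it vanishes at the rational points where $\ell(w)=0$ or $m(v)=0$.

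Consider the scheme defined by $\ell(v)=m(w)=\ell(w)=0$. Over the pairs of independent forms $(\ell,m)$ it is a vector bundle of total dimension $4n-3$. The remaining part has dimension at most $3n-1<4n-3$. So it is an irreducible, generically reduced complete intersection, and its rational points are dense. The same holds with $m(v)$ in place of $\ell(w)$. Hence the complete intersection ideal $(\ell(v),m(w),\ell(w)m(v))$ is radical and contains our polynomial. Comparing multidegrees gives
\[
 \beta(c\ell^av,c'm^bw)=\ell(w)\,m(v)\,s(\ell,m)
\]
for a unique polynomial $s$ of bidegree $(a-1,b-1)$, with $s=0$ if $ab=0$.

For $a,b\geq1$, set $\langle ac\ell^{a-1},bc'm^{b-1}\rangle=s(\ell,m)$. By uniqueness, $s$ is bilinear in $(c,c')$, so polarization defines a bilinear map on $R\times R$. It is alternating because $\beta$ is. The stated formula holds on a spanning set, hence everywhere.
\end{proof}

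\begin{proof}[Proof of Theorem~\ref{thm:lie}]
Take three shears $\xi_i=c_i\ell_i^{a_i}v_i$, and put $f_i=a_ic_i\ell_i^{a_i-1}$ and $p_{ij}=\ell_i(v_j)$. Then $J_{\xi_i}=f_i\,v_i\ell_i$ and $\beta(\xi_i,\xi_j)=p_{ij}p_{ji}\langle f_i,f_j\rangle$. The Jacobi identity for the fields $D\xi_i$ reads
\[
 \sum_{\text{cyclic}}\Bigl([D\xi_1,\beta(\xi_2,\xi_3)]+\beta(\xi_1,[\xi_2,\xi_3])\Bigr)=0 .
\]
By \eqref{eq:jac} and Lemma~\ref{lem:defect},
\[
 \beta(\xi_1,[\xi_2,\xi_3])=p_{13}p_{31}\langle f_1,\xi_2f_3\rangle-p_{12}p_{21}\langle f_1,\xi_3f_2\rangle+q\,\langle f_1,f_2f_3\rangle,
\]
where $q=p_{13}p_{32}p_{21}-p_{12}p_{23}p_{31}$. Put
\begin{align*}
 T_1&=[D\xi_1,\langle f_2,f_3\rangle]-\langle\xi_1f_2,f_3\rangle-\langle f_2,\xi_1f_3\rangle,\\
 \Sigma&=\langle f_1,f_2f_3\rangle+\langle f_2,f_3f_1\rangle+\langle f_3,f_1f_2\rangle,
\end{align*}
and define $T_2,T_3$ by cyclic permutation. The identity becomes
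\[
 p_{23}p_{32}T_1+p_{31}p_{13}T_2+p_{12}p_{21}T_3+q\,\Sigma=0 .
\]
Suppose that $\ell_1,\ell_2,\ell_3$ are independent. Then the numbers $p_{ij}$, $i\neq j$, can be prescribed freely. Note that $T_1$ does not depend on $v_2,v_3$, and that $\Sigma$ depends on none of the $v_i$. Choosing $v_2,v_3$ with $p_{12}=p_{13}=0$ and $p_{23}=p_{32}=1$ gives $T_1=0$. Likewise $T_2=T_3=0$, and choosing $q\neq0$ gives $\Sigma=0$. By density and multilinearity, we obtain for all $\xi\in\fs$ and $f,f',f''\in R$
\begin{gather*}
 [D\xi,\langle f,f'\rangle]=\langle\xi f,f'\rangle+\langle f,\xi f'\rangle,\\
 \langle f,f'f''\rangle+\langle f',f''f\rangle+\langle f'',ff'\rangle=0 .
\end{gather*}

The second identity says that $\langle f,f'\rangle=\kappa(f\,df')$ for a linear map $\kappa$ on $C(R)$. Thus $\beta(\xi,\eta)=\kappa(\tr(J_\xi\,dJ_\eta))$. The first says that $[D\xi,\kappa(\omega)]=\kappa(\LL_\xi\omega)$. It follows that
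\[
 [\beta(\xi,\eta),\kappa(\omega)]=\kappa\bigl([\LL_\xi,\LL_\eta]\omega-\LL_{[\xi,\eta]}\omega\bigr)=0 .
\]
The values of $\beta$ span the image of $\kappa$, so this image is commutative. Hence $\widehat D(\xi,\omega)=D\xi+\kappa(\omega)$ is a homomorphism.
\end{proof}

\begin{example}\label{ex:exotic}
For the action of $G$ on $B^n$, where $B$ is any finite-dimensional algebra with a homomorphism $F\to B$, we have $\beta=0$. Hence $\kappa=0$ for every action obtained from it by passing to stable subvarieties and subfields.

Now let $A=\CC[\epsilon_1,\dots,\epsilon_n]/(\epsilon_1,\dots,\epsilon_n)^2$, with $L=\CC$ and the inclusion $F\to A$. Then $Z_A=0$ and $C(A)\simeq\bigwedge^2\CC^n$. By \eqref{eq:delta}, the field $\kappa(x_1\,dx_2)$ on $W_A$ takes the value $-\epsilon_1\,d\epsilon_2\neq0$ at the point $(\epsilon,1)$. So the action of $G$ on the complex affine variety $W_A$ does not come from points and jets alone.
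\end{example}

\section{Subalgebras of finite codimension}\label{sec:codim}

Let $L$ be an algebraically closed field of characteristic zero. Put $P=F\otimes_\QQ L$, $\OO=P[x_1,\dots,x_n]$ and $\hs_L=\hs\otimes_\QQ L$. The elements of $\hs_L$ are pairs consisting of a divergence-free field with coefficients in $\OO$ and a class in $\Omega^1_{\OO/L}/d\OO$. For an ideal $I\subseteq\OO$, let $\hs_L(I)$ be the set of pairs $(\xi,\omega)$ such that $\xi$ has coefficients in $I$ and $\omega$ has a representative in $I\Omega^1_{\OO/L}$.

\begin{proposition}\label{prop:codim}
Every $L$-subalgebra $\fh\subseteq\hs_L$ of finite codimension contains $\hs_L(I)$ for some ideal $I$ of finite codimension.
\end{proposition}

\begin{proof}
Let $\fh_1$ be the kernel of the action of $\fh$ on $\hs_L/\fh$, and define $\fh_2$ from $\fh_1$ in the same way. These subalgebras have finite codimension, and $[\fh_2,\hs_L]\subseteq\fh_1$, $[\fh_1,\hs_L]\subseteq\fh$.

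Fix $k$. The elements $r\in P[x_k]$ with $r\partial_i\in\fh_2$ for all $i\neq k$ form a subspace of finite codimension. Let $\fa_k\subseteq P[x_k]$ be the ideal it generates. For distinct $i,j,k$ and $s\in P[x_k]$, we have $[r\partial_i,x_is\partial_j]=rs\partial_j$ in $\hs_L$. Hence
\[
 r\partial_j\in\fh_1\qquad\text{for all $r\in\fa_k$ and $j\neq k$.}
\]

\emph{Forms.} Let $r\in\fa_k$, $f\in\OO$ and $s\in P[x_l]$, and choose $j\notin\{k,l\}$. Then $\LL_{r\partial_j}(f\,ds)=r\,\partial_jf\,ds$ lies in $\fh$. The map $\partial_j$ is surjective on $\OO$, and such elements $s$ generate $\OO$. So $\fh$ contains the image of $\fa\,\Omega^1_{\OO/L}$, where $\fa=\sum_k\fa_k\OO$.

\emph{Fields.} Put $H_{ij}(f)=\partial_jf\,\partial_i-\partial_if\,\partial_j$. The set $\fb_k=\{r\in\fa_k\mid\partial_kr\in\fa_k\}$ is an ideal of finite codimension in $P[x_k]$. Hence $\fb=\sum_k\fb_k\OO$ has finite codimension in $\OO$. For $r\in\fb_k$ and $i\neq k$, a direct computation gives
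\[
 [r\partial_i,H_{ij}(f)]=\bigl(H_{ij}(r\,\partial_if),\ \partial_kr\cdot d(\partial_iH_{ij}(f)_k)\bigr),
\]
both for $j=k$ and for $j\neq k$. The second component lies in $\fh$ by the previous step. Since $H_{ij}=-H_{ji}$, we conclude that $H_{ij}(\fb)\subseteq\fh$ for all $i\neq j$.

\emph{The ideal.} Choose non-constant polynomials $q_k\in\fb\cap L[x_k]$, put $\fb_0=\fb\cap P$, and let
\[
 I=\fb_0\OO+(q_1^2,\dots,q_n^2)\subseteq\fa .
\]
This ideal has finite codimension. It remains to show that a divergence-free field with coefficients in $I$ lies in $\sum H_{ij}(\fb)$. Equivalently, a closed $(n-1)$-form over $P$ with coefficients in $I$ must have a primitive with coefficients in $\fb$.

Split the vector space $P$ as $\fb_0\oplus P'$. On the first summand we apply the Poincar\'e lemma. For the second we may work over $L$. Let $K^\bullet\subseteq\Omega^\bullet_{L[x]/L}$ be the differential ideal generated by the $q_k^2$. The quotient is the tensor product of the de Rham complexes of the algebras $L[x_k]/(q_k^2)$, so its cohomology is concentrated in degree zero. Hence $H^p(K^\bullet)=0$ for $p\geq2$, and in particular for $p=n-1$. The complex $K^\bullet$ contains all forms with coefficients in $(q_1^2,\dots,q_n^2)$, and its elements have coefficients in $(q_1,\dots,q_n)$. This gives the required primitive.
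\end{proof}

\section{Classification of the actions}\label{sec:class}

Let $L$ be an algebraic closure of $M$, and let $x\in X(L)$ be the generic point. Every birational map and every rational vector field of $X$ is regular at $x$. By Theorem~\ref{thm:lie}, the Lie algebra $\hs_L$ acts on $X_L$ by rational vector fields. Its isotropy algebra $\fh$ at $x$ has finite codimension. Choose $I$ as in Proposition~\ref{prop:codim}, and put
\[
 A=\OO/I,\qquad a=(x_1,\dots,x_n)\bmod I,\qquad w_0=(a,1)\in\widetilde W_A .
\]
Modulo exact forms, $\OO\,dI$ is contained in $I\Omega^1_{\OO/L}$. Hence \eqref{eq:delta} shows that
\begin{equation}\label{eq:iso}
 \text{the isotropy algebra of $w_0$ is contained in $\hs_L(I)\subseteq\fh$.}
\end{equation}

Let $\Gamma$ be the free group on the set of coordinate shears. It acts on $X$ through $\rho$, and on $\widetilde W_A$ through the preferred lifts. Let $\widetilde Y$ be the closure of $\Gamma w_0$. Let $Z\subseteq\widetilde W_A\times X_L$ be the closure of $\Gamma z_0$, where $z_0=(w_0,x)$. We will show that $Z$ is the graph of a rational map.

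\begin{lemma}\label{lem:finite}
The varieties $Z$ and $\widetilde Y$ are irreducible, and the projection $Z\to\widetilde Y$ is dominant and generically finite.
\end{lemma}

\begin{proof}
For coordinate shears $\xi_1,\dots,\xi_r$, consider the rational map
\[
 \Phi(t)=\exp(t_1\xi_1)\cdots\exp(t_r\xi_r)\,z_0
\]
on $\AA^r_L$. It is regular at the points of $\QQ^r$. The closures of the images of these maps are irreducible, and any two lie in a third. So $Z$ is one of them. In particular, $Z$ and $\widetilde Y$ are irreducible and the projection is dominant.

Let $\mathcal T$ be the space of values of $\hs_L$ at $z_0$. The coordinate shears are tangent to $Z$ and generate $\hs$, so $\dim\mathcal T\leq\dim Z$. Conversely, transport the vector $\partial\Phi/\partial t_i$ back to $z_0$ by the inverse of the product of flows. The result is a rational function of $t$. Its Taylor coefficients at $0$ are values at $z_0$ of iterated brackets of the $\xi_j$, so it takes values in $\mathcal T$. Hence $d\Phi$ has rank at most $\dim\mathcal T$, and $\dim Z=\dim\mathcal T$.

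In the same way, $\dim\widetilde Y$ is the codimension of the isotropy algebra of $w_0$. By \eqref{eq:iso}, the points $z_0$ and $w_0$ have the same isotropy algebra.
\end{proof}

Let $\Gamma_L\subseteq\Aut(\widetilde W_A)$ be generated by the lifted flows of the coordinate shears at all times $t\in L$. The orbits of a group generated by $\GG_a$-actions on an affine variety are locally closed \cite[Proposition~1.3]{AFKKZ13}. Thus $Y^\circ=\Gamma_Lw_0$ is a smooth dense open subset of $\widetilde Y$.

\begin{lemma}\label{lem:sc}
The variety $Y^\circ$ is simply connected.
\end{lemma}

\begin{proof}
The field $L$ is abstractly isomorphic to $\CC$, so we may use the classical topology. An equivariant morphism between $\Gamma_L$-orbits is topologically locally trivial over a dense open set \cite{Ve76}. By homogeneity it is a fibre bundle.

We factor the reduction map
\[
 \widetilde W_A\to\overline W=(A/\fr)^n\times\SL_N(A/\fr)
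\]
into a tower of equivariant maps whose fibres are torsors under vector groups. Starting from $\overline W$, we first refine the coordinate in $A^n$ along the powers of $\fr$. We then refine the coordinate in $\mathbf G_A$ along the derived series of $\mathbf U_A$.

At each step, the stabilizer of a point acts on the fibre over that point by translations. In the first steps this holds because the stabilizer fixes the component in $\SL_N(A/\fr)$, so its Jacobian matrices at that point are the identity modulo $\fr$. In the later steps it acts by left multiplication by elements of the relevant commutative subquotient. The fibres of the induced maps between orbits are therefore locally closed cosets of subgroups of vector groups, that is, affine spaces. Hence $Y^\circ$ is homotopy equivalent to its image $\overline Y\subseteq\overline W$.

The maximal ideals of $A$ are distinct pairs $(\sigma,p)$, where $\sigma\colon F\to L$ is a field embedding and $p\in L^n$. Let $d_\sigma$ be the number of pairs with first entry $\sigma$. Shears with a fixed direction commute, so $\Gamma_L$ contains the lifts of all coordinate shears with coefficients in $\OO$. Distinct embeddings $\sigma$ are linearly independent. Thus $\Gamma_L$ acts on $\overline W$ through the full product of one copy of $\STame(\AA^n_L)$ for each $\sigma$.

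By polynomial interpolation, $\STame(\AA^n_L)$ is transitive on tuples of distinct points, and the stabilizer of a tuple realizes arbitrary Jacobian matrices in $\SL_n(L)$ at its points. So $\overline Y$ is the product over $\sigma$ of $\SL_n^{d_\sigma}$ and the space of ordered $d_\sigma$-tuples of distinct points in $\AA^n_L$. This product is simply connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The flow of each coordinate shear restricts to a rational $\GG_a$-action on $Z$ over $L$. So every element of $\Gamma_L$ lifts to an automorphism of $L(Z)$. The normalization of $Y^\circ$ in $L(Z)$ is finite by Lemma~\ref{lem:finite}. Its branch locus is $\Gamma_L$-stable and hence empty. By Lemma~\ref{lem:sc}, the projection $Z\to\widetilde Y$ is birational.

We obtain a $\Gamma$-equivariant rational map $\psi\colon\widetilde Y\dashrightarrow X_L$. The closure of its image contains the generic point $x$ of $X$. Therefore $\psi$ induces an embedding $M\hookrightarrow L(\widetilde Y)$ over $\CC$.

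The kernel of $\Gamma\to G$ acts trivially on $X$. By (K2), it acts on $\widetilde W_A$ by central translations coming from $K_2(N,F)$. By (K3), all of these translations occur, already for words in linear shears. Hence $\widetilde Y$ and $\psi$ are invariant under their Zariski closure $Z_A$. The quotient $Y=\widetilde Y/Z_A$ is the closure of a $G$-orbit in $W_A$, and $M$ embeds equivariantly in $L(Y)$.
\end{proof}

\section{Applications}\label{sec:appl}

We regard $M$ as a subfield of $L(Y)$, as in Theorem~\ref{thm:main}. The fields $\delta(\xi,\omega)$ restrict to $\widehat D(\xi,\omega)$ on $M$, because this holds for the coordinate shears. Fix an algebraically closed field $\Lambda\supseteq L$ of infinite transcendence degree over $L$.

A $\CC$-embedding $y\colon L(Y)\to\Lambda$ determines a $\Lambda$-algebra $A_y=A\otimes_{L,y}\Lambda$ and a point of $W_{A_y}$, which we also denote by $y$. It thus determines a ring homomorphism $R\to A_y$. Let $\supp(y)$ be the finite set of its compositions with the $\Lambda$-algebra homomorphisms $A_y\to\Lambda$. We write these compositions as pairs $(\sigma,p)$, with $\sigma\colon F\to\Lambda$ and $p\in\Lambda^n$. The group $G$ acts on such pairs by $g(\sigma,p)=(\sigma,g^\sigma(p))$, and $\supp(gy)=g\supp(y)$.

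\subsection{Symmetric powers}

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
For a $\CC$-embedding $x\colon M\to\Lambda$, let $S(x)$ be the intersection of the sets $\supp(y)$ over all $y$ extending $x$. This finite set depends equivariantly on $x$, both for $G$ and for $\Aut(\Lambda/\CC)$.

We claim that $S(x)$ is non-empty. Otherwise there are $y_1,\dots,y_s$ extending $x$ whose supports have empty intersection. Let $I_j\subseteq R\otimes_\QQ\Lambda$ be the ideal of elements that vanish in $A_{y_j}$ together with their first partial derivatives. It has finite codimension, and its set of zeros is $\supp(y_j)$.

Choose $0\neq v\in\QQ^n$ such that the projection along $v$ is injective on the finite set of points occurring in these supports. Then the intersections of the $I_j$ with the ring of $v$-invariants have no common zero, so their sum is the whole ring of $v$-invariants. If $f\in I_j$ is $v$-invariant, then $\delta(fv)$ vanishes at $y_j$ by \eqref{eq:delta}, and so $\widehat D(fv)$ vanishes at $x$. Hence $D$ is zero on all shears with direction $v$. By conjugation it is zero on all shears, which contradicts the non-triviality of $\rho$.

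Identify $M$ with $x(M)$, and let $(\sigma,p)\in S(x)$. Since $S(x)$ is stable under $\Aut(\Lambda/M)$, the field $\sigma(F)$ lies in a finite extension $M'$ of $M$. The group $F^*$ is divisible and $M'^*/\CC^*$ is free abelian, so $\sigma(F)\subseteq\CC$. The $d$ elements of $S(x)$ with first entry $\sigma$ therefore form an $M$-point of $\Sym^d(\AA^n)$. This is a rational map $\pi$ with $\pi\circ\rho(g)=g^\sigma\circ\pi$.

The closure of the image of $\pi$ is stable under the flows of shears with rational coefficients, hence under $\STame(\AA^n)$. It contains a cycle of $d$ distinct points, so $\pi$ is dominant. Finally, if $\rho(g)$ is the identity, then $g^\sigma$ acts trivially on $\Sym^d(\AA^n)$, and $g$ is the identity.
\end{proof}

\subsection{Extension to wild automorphisms}

\begin{lemma}\label{lem:dense}
Let $w$ be a point of a variety $W_A$, or of a product of two such varieties. Then $gw\in\overline{Gw}$ for all $g\in\SAut(\AA^n)$.
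\end{lemma}

\begin{proof}
We treat one factor, as the argument for two is identical. Write $w=(a,h)$. After composing with an affine map in $G$, we may assume that $g(0)=0$ and $J_g(0)=1$. Then $g_t(x)=t^{-1}g(tx)$ is an automorphism over $F[t]$ with Jacobian one, and $g_0$ is the identity. By (K1), we can write $J_{g_t}$ as a product of elementary matrices over $R[t]$. Hence there is a morphism $\gamma\colon\AA^1_L\to W_A$ with $\gamma(t)=g_tw$ for $t\in\QQ$.

The field $\xi_t=\dot g_t\circ g_t^{-1}$ lies in $\fs[t]$. The right logarithmic derivative of the corresponding product of root elements is the value at $a$ of an element of $(\fsl_N(R)\oplus C(R))[t]$. Its first component is $\dot J_{g_t}J_{g_t}^{-1}=J_{\xi_t}\circ g_t$. We transport its second component by $g_t$ and find $\omega_t\in C(R)[t]$ with
\[
 \dot\gamma(t)=\delta(\xi_t,\omega_t)_{\gamma(t)} .
\]
All fields in $\delta(\hs)$ preserve the ideal of $\overline{Gw}$. So every function in this ideal vanishes along $\gamma$ to infinite order at $t=0$. In particular, it vanishes at $\gamma(1)=gw$.
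\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ext}]
By Lemma~\ref{lem:dense}, the variety $Y$ is stable under $\SAut(\AA^n)$. It suffices to show that the subfield $M\subseteq L(Y)$ is stable as well.

Let $f\in M$ and $g\in\SAut(\AA^n)$, and let $y,y'\colon L(Y)\to\Lambda$ be $\CC$-embeddings that agree on $M$. Consider the rational function $f(y_1)-f(y_2)$ on the product of the two corresponding base changes of $Y$. It is regular along the $\SAut(\AA^n)$-orbit of $(y,y')$. It vanishes along the $G$-orbit, because $M$ is $G$-stable. By Lemma~\ref{lem:dense}, it vanishes at $(gy,gy')$. Thus $f\circ g$ takes the same value under any two embeddings that agree on $M$. In characteristic zero this implies $f\circ g\in M$.
\end{proof}

\subsection{Products with affine space}

The next lemma is an analogue, for normal varieties, of a regularity criterion of Kraft for affine varieties \cite{Kr18}.

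\begin{lemma}\label{lem:reg}
Let $\varphi\colon\GG_a\times X\dashrightarrow X$ be a rational action on a normal variety such that $\varphi_q\in\Aut(X)$ for all $q\in\QQ$. Then $\varphi$ is a morphism.
\end{lemma}

\begin{proof}
Let $p\in X$. Choose an affine open set $U$ that contains $\varphi_q(p)$ for infinitely many $q\in\QQ$, and let $f$ run through finitely many generators of $\OO(U)$.

For all but finitely many $q$, the polar divisor of $f\circ\varphi$ meets $\{q\}\times X$ in pure codimension one, and no component of the intersection lies in the divisor of zeros. Each such component is then a pole of $f\circ\varphi_q$. Hence there is a $q$ for which no $f\circ\varphi$ has a pole through $(q,p)$. By normality, $\varphi$ is regular at $(q,p)$.

The domain of $\varphi$ is stable under rational translations of the first factor. Its complement therefore meets $\GG_a\times\{p\}$ in a proper closed subset that is stable under $\QQ$, and such a subset is empty.
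\end{proof}

\begin{proposition}\label{prop:prod}
Let $X$ be normal and let $\rho\colon G\to\Aut(X)$ be non-trivial. Then the map $\pi$ of Corollary~\ref{cor:sym} is a morphism. Moreover, $X\simeq\AA^n\times Z$, where the first projection is the barycentre of $\pi$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:unip} and Lemma~\ref{lem:reg}, the flow of each shear is a regular $\GG_a$-action on $X$. Suppose that $\pi$ is not a morphism. Since $X$ is normal and $\Sym^d(\AA^n)$ is affine, the indeterminacy locus has a component $\Delta$ of codimension one. This locus is stable under the flows, and $\GG_a$ is connected, so $\rho(G)$ preserves $\Delta$.

Extend the valuation of $\Delta$ to the algebraic closure $L$ of $M$, and write $\pi$ as a cycle $p_1+\dots+p_d$ with $p_j\in L^n$. Let $\mu$ be the least valuation of a coordinate of one of the $p_j$. Then $\mu<0$. By equivariance, $\mu$ does not change if we apply $g^\sigma$ to the cycle, for any $g\in G$. However, if $\mu$ is attained by an $i$-th coordinate, then $x_l\mapsto x_l+x_i^2$ with $l\neq i$ produces a coordinate of valuation $2\mu$. This is a contradiction, so $\pi$ is a morphism.

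The flows of $\partial_1,\dots,\partial_n$ define a regular action of $\GG_a^n$ on $X$. The barycentre $b\colon X\to\AA^n$ of $\pi$ is equivariant for the rational translations, and hence for $\GG_a^n$. The action map $\GG_a^n\times b^{-1}(0)\to X$ is therefore an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyl}]
Part (1) follows from Proposition~\ref{prop:prod}. For the last assertion of the theorem, lift the action to the normalization. By Proposition~\ref{prop:prod}, the normalization is $\AA^n$, and the rational translations act on it as translations. The preimage of the non-normal locus is a proper closed subset that is stable under them, so it is empty.

We turn to (2). If $\OO(Z)=\CC$, then every automorphism of $\AA^n\times Z$ permutes the fibres of the first projection. If moreover $\Aut(Z)$ is trivial, this gives $\Aut(\AA^n\times Z)=\Aut(\AA^n)$.

Conversely, suppose that $\Aut(X)\simeq\Aut(\AA^n)$. By (1), we have $X\simeq\AA^n\times Z$. Fix an isomorphism $\Theta\colon\Aut(\AA^n\times Z)\to\Aut(\AA^n)$, and restrict it to $G$ acting on the first factor. For this action on $\AA^n$ we have $d=1$ for reasons of dimension, and $\pi$ is an isomorphism by Proposition~\ref{prop:prod}. After a conjugation, we may thus assume that $\Theta(g)=g^\sigma$ for all $g\in G$.

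An automorphism of $\AA^n$ that commutes with all rational translations is a translation. It is trivial if it also commutes with $\SL_n(\QQ)$. Since $\Aut(Z)$ commutes with $G$, it follows that $\Aut(Z)$ is trivial.

Finally, suppose that $\OO(Z)\neq\CC$. Choose a non-zero $f\in\OO(Z)$ that has a zero. The automorphism $u\colon(p,z)\mapsto(p+f(z)e_1,z)$ commutes with all translations, so $\Theta(u)$ is a non-trivial translation. All non-trivial translations are conjugate in $\Aut(\AA^n)$. Hence $u$ is conjugate to $(p,z)\mapsto(p+e_1,z)$. This is impossible, since only $u$ has fixed points.
\end{proof}

\end{document}
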